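\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Path}{\textsc{Path}}
\newcommand{\Targets}{\textsc{Targets}}
\newcommand{\Cycle}{\textsc{Cycle}}
\newcommand{\defproblem}[3]{\vspace{3mm}\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{#1}\\ {\bf Input:} #2\\ {\bf Task:} #3\end{minipage}}\vspace{3mm}}

\begin{document}
\title{Long Circuits and Long Cycles:\\ A Guarantee Polynomial in the Optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A circuit is a closed walk that repeats no edge, and a cycle is a circuit that repeats no vertex. Finding a longest one is NP-hard in both cases. We ask how long a circuit or cycle can be found in polynomial time, in terms of the optimum $L$ alone. We consider the following problems on undirected graphs:
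\begin{itemize}
\item \textsc{Longest Circuit}: find an Eulerian subgraph with as many edges as possible.
\item \textsc{Marked Cycle}: given a set of marked edges, find a cycle containing as many of them as possible.
\end{itemize}
Our main result is that there is an absolute constant $c>0$ such that, for both problems, a solution of value at least $L^c$ can be found in deterministic polynomial time. The bound depends neither on the size of the graph nor on its degrees. When all edges are marked, it improves the bound $2^{\Omega(\sqrt{\log L})}$ of Gabow and Nie for \textsc{Longest Cycle} to a polynomial one, for every value of $L$.
\end{abstract}

\section{Introduction}
By Euler's theorem, it is easy to decide whether a graph has a circuit through all its edges. Finding a long circuit in a graph that is not Eulerian is a different matter, and it is closely tied to the search for long cycles. Fomin and Golovach~\cite{FG} used this connection to find a circuit with at least $k$ edges in an undirected $n$-vertex graph in time $2^{O(k)}n^{O(1)}$. In polynomial time, such algorithms reach only logarithmic length. This leads to the optimization problems

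\defproblem{Longest Circuit}{An undirected graph $G$}{Find a circuit of $G$ with the maximum number of edges}

\noindent and

\defproblem{Marked Cycle}{An undirected graph $G$ and a set of marked edges}{Find a cycle of $G$ with the maximum number of marked edges}

The second problem contains the first, and it is \textsc{Longest Cycle} when all edges are marked. Let $L$ denote the optimum. Color coding~\cite{AYZ} finds paths of length $\Omega(\log L)$, and Bj\"orklund and Husfeldt~\cite{BH} reached $\Omega((\log L/\log\log L)^2)$. Gabow~\cite{Gabow} found cycles of length $2^{\Omega(\sqrt{\log L/\log\log L})}$. Gabow and Nie~\cite{GN} improved this to $2^{\Omega(\sqrt{\log L})}$ and extended it to circuits. As Fomin, Golovach, Sagunov and Simonov~\cite{FGSS} point out, this is still smaller than every power $L^{\varepsilon}$.

Polynomial bounds are known when the maximum degree $\Delta$ is bounded~\cite{JW,FMS,CGYZ}. In particular, Feder and Motwani~\cite{FM} find cycles of length $L^{\Omega(1/\log\Delta)}$. They also obtain $L^{\Omega(1/(\log(n/L)+\log\log n))}$, which is useful when $L$ is close to $n$. On the negative side, no constant-factor approximation exists unless $\mathrm{P}=\mathrm{NP}$~\cite{KMR}. Under the same assumption, longest directed paths and cycles cannot be approximated within $n^{1-\varepsilon}$~\cite{BHK}, so a guarantee of $L^c$ is impossible for directed graphs.

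\medskip\noindent\textbf{Our results.}
We show that a solution of value $L^c$ can be found for \textsc{Marked Cycle} and \textsc{Longest Circuit} in polynomial time, where $c>0$ is an absolute constant. This holds however small $L$ is compared with $n$. It follows from a weighted statement (Theorem~\ref{thm:main}): for a large constant $p$, we find an $(x,y)$-path whose weight is at least the $\ell_p$-norm of the weights on any $(x,y)$-path. We also obtain a cycle of length $2\delta+\Omega(k^c)$ in a 2-connected graph of minimum degree $\delta$ that has a cycle of length $2\delta+k$. Our constant $c$ is very small and the degree of the running time is very large; we do not optimize either. Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
 & Earlier guarantee & This paper\\ \hline
\textsc{Longest Cycle} & $2^{\Omega(\sqrt{\log L})}$~\cite{GN}, $L^{\Omega(1/\log\Delta)}$~\cite{FM} & $L^c$, Thm~\ref{thm:marked}\\ \hline
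\textsc{Longest Circuit} & $2^{\Omega(\sqrt{\log L})}$~\cite{GN} & $L^c$, Thm~\ref{thm:marked}\\ \hline
Cycle above Dirac's bound & $2\delta+2^{\Omega(\sqrt{\log k})}$~\cite{FGSS} & $2\delta+\Omega(k^c)$, Cor.~\ref{cor}\\ \hline
\end{tabular}
\caption{Lengths that can be reached in polynomial time.}\label{tab}
\end{table}

The proof grows a subdivision of a 3-connected graph of bounded degree, offering it heavy paths before light ones. If it absorbs many paths, the theorem of Feder and Motwani gives a heavy cycle. Otherwise it cuts every path of the input graph into a few segments of controlled weight.

Several ingredients have predecessors. Blocking the vertices of high degree is in the spirit of F\"urer and Raghavachari~\cite{FR}. Lemma~\ref{lem:BL} is a weak form of a theorem of Bondy and Locke~\cite{BL}. The graph product in Lemma~\ref{lem:special} follows the self-improvement technique of~\cite{KMR}. Merging two cycles along three disjoint paths is taken from Gabow~\cite{Gabow}.

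The paper is organised as follows. Section~\ref{sec:defs} fixes notation and collects tools. In Section~\ref{sec:frames} we construct the subdivision and the segments. Section~\ref{sec:main} contains the recursive algorithm, and Section~\ref{sec:circuits} applies it to circuits and cycles.

\section{Basic definitions and preliminaries}\label{sec:defs}

\noindent{\bf Graphs.}
Graphs are undirected and simple, except for bonds (two vertices joined by parallel edges). Edges have non-negative integer weights. For a subgraph $P$, let $w(P)$ be its weight, $\mu(P)=\sum_{e\in E(P)}w(e)^p$ its \emph{mass}, and $\|P\|=\mu(P)^{1/p}$ its \emph{norm}. Here $p$ is a sufficiently large absolute constant. No other constant depends on $p$. We put
$$K=1000,\qquad \theta=0.99,\qquad \Lambda=10^6 .$$
An \emph{$X$-path} has distinct ends in $X$ and no inner vertex in $X$. For a subgraph $H$, an \emph{$H$-path} is a $V(H)$-path with no edge in $H$. A \emph{pass} through a vertex set $F$ is a path with at least one inner vertex, all its inner vertices in $F$, and both ends outside $F$.

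If $C$ is a cycle of a 2-connected graph and $x\ne y$, then two disjoint paths from $\{x,y\}$ to $C$, together with the better arc of $C$, form an $(x,y)$-path with at least half the weight of $C$. The same holds for mass. We refer to this as \emph{halving}.

\medskip\noindent{\bf Cycles through given edges.}
For fixed $k$, a path or cycle containing $k$ given edges or paths can be found in polynomial time if one exists~\cite{RS}. We use this without further mention.

In a 3-connected graph, any two edges and a vertex lie on a cycle~\cite{Dirac}. Any three edges lie on a cycle unless they have a common end or form an edge cut. For independent edges this is due to Lov\'asz~\cite[Problem 6.67]{Lovasz}; if two of the edges share an end, it follows from the 2-connectivity of the graph without that end. Two edges of a 3-connected graph lie in at most one cut of three edges, since two such cuts would differ by a cut of two edges.

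A graph is \emph{3-cyclable} if any three of its vertices lie on a cycle.

\begin{theorem}[\cite{FM}]\label{thm:FM}
In an $n$-vertex 3-cyclable graph of maximum degree $\Delta$, a cycle of length $n^{\Omega(1/\log\Delta)}$ can be found in polynomial time.
\end{theorem}

\noindent{\bf Tutte decompositions.}
A 2-connected graph with a root edge has a rooted decomposition along its 2-separations, of linear size and computable in polynomial time~\cite{Tutte,HT}. We split polygons further into triangles. Thus each node has a \emph{skeleton} that is a bond, a triangle, or a simple 3-connected graph; in the last case the node is \emph{rigid}.

One edge of each skeleton is its \emph{parent edge}, and at the root this is the root edge. Every other edge $xy$ is real or leads to a child. It stands for a subgraph containing an $(x,y)$-path, called its \emph{region}. Regions of different edges of a skeleton share only ends. The nodes containing a given vertex form a subtree. Paths and cycles of skeletons lift to the graph.

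A \emph{frame} is a subgraph that is a subdivision of a 3-connected graph. The paths that replace edges are its \emph{links}. All branch vertices of a frame $H$ in a graph $G'$ lie in one rigid skeleton of a block of $G'$, which we call the \emph{core}.

Let $X$ be the vertex set of the core. Each component of $G'-X$ has at most two neighbors. The core consists of $G'[X]$ and of an edge $xy$ for each component with neighborhood $\{x,y\}$. The region of $xy$ comprises all these components, and the real edge $xy$ if present. The frame $H$ projects to a frame of the core with the same branch vertices. Deleting edges outside $H$ can only shrink $X$.

\medskip\noindent{\bf Rails and rungs.}
Let $R$ be a path. Consider three paths, called \emph{rails}, that start at a common vertex and are otherwise disjoint, except that they may all end at a common vertex. Assume that both ends of $R$ lie on the rails. Assume also that no such system with the same ends, inside the union of $R$ and the rails, has fewer edges outside $R$. We obtain such rails by minimum-cost flow. The edges of $R$ off the rails form paths that meet the rails exactly in their ends. We call these paths \emph{rungs}.

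\begin{lemma}\label{lem:rails}
No rail contains both ends of a rung. The rungs can be split into six classes, each consisting of disjoint rungs that join the same two rails in the same order.
\end{lemma}
\begin{proof}
If a rail contains both ends of a rung, reroute it along the rung. If two rungs between the same rails cross, exchange the tails of these rails along them. In both cases the discarded parts form a cycle with the rungs used, so they contain an edge outside $R$. This contradicts minimality. Finally, only rungs that are consecutive on $R$ can share an end. Color the rungs alternately along $R$, and classify them by color and pair of rails.
\end{proof}

\begin{lemma}\label{lem:BL}
Let $R$ be a path in a 3-connected graph $G$. In polynomial time we can find a cycle containing at least $1/9$ of the weight of $R$; the same holds for mass. If $X$ is disjoint from $R$ and $|X|\geq2$, we can also find an $X$-path containing at least $1/54$ of the weight of $R$.
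\end{lemma}
\begin{proof}
Take rails between the ends of $R$. One of the three rails or six classes carries $1/9$ of the weight. A rail is closed into a cycle by another rail. A class is traversed by zigzagging between its two rails, and the third rail closes the cycle.

For the second claim, do this after turning $X$ into a clique. By minimality each rail has at most two vertices in $X$. If the cycle has between two and six vertices in $X$, they cut it into at most six parts, and we take the best one. If it has at most one, it lies in $G$. We join it to $X$ by two disjoint paths, one of them trivial if the cycle meets $X$, and take the better arc.
\end{proof}

\begin{lemma}\label{lem:special}
For every $D$ there is $\gamma>0$ such that, in a 3-connected graph $G$ of maximum degree at most $D$ with $N$ special edges, a cycle with $\Omega(N^\gamma)$ special edges can be found in polynomial time.
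\end{lemma}
\begin{proof}
Greedily choose a matching $s_0,\dots,s_q$ of special edges, no three of which form a cut, with $q=\Omega(\sqrt N)$. We may assume $q\geq2$. Let $G_1=G$. Obtain $G_{j+1}$ from $G$ by replacing each $s_i$, $i\geq1$, with a copy of $G_j-s_0$ attached at the ends of $s_0$. All degrees are at most $2D$.

We claim that any three objects of $G_j$, each a vertex or the edge $s_0$, lie on a cycle. If all three lie inside one copy, use induction and replace the root edge of that copy by a path outside it. Otherwise each copy contains at most two of them. Take a cycle of $G$ through the corresponding vertices and edges $s_i$, and apply induction in each copy to its objects and its root edge.

Thus Theorem~\ref{thm:FM} gives a cycle of $G_j$ of length at least $q^{(j-1)\gamma_0}$, for some $\gamma_0=\gamma_0(D)>0$. Let $n=|V(G)|$ and choose the least $j$ with $q^{(j-1)\gamma_0/2}\geq n^2$. Then $j=O(\log n)$ and $G_j$ has polynomial size. The cycle projects to a cycle of $G$ in the smallest copy containing it, and in every copy that it traverses. If each projection has at most $h\geq 1$ special edges, its length is at most $njh^{j-1}$. Hence $h=\Omega(q^{\gamma_0/2})$.
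\end{proof}

\noindent{\bf The three procedures.}
Our algorithm consists of the following mutually recursive procedures.
\begin{itemize}
\item $\Path(\tau)$ is given a graph and vertices $x,y$. It returns an $(x,y)$-path of weight at least $\min\{\tau,\|P\|\}$ for every $(x,y)$-path $P$. It does the same for every region of the decomposition rooted at $xy$. Its \emph{rank} is $\tau$.
\item $\Targets(\alpha)$ is given a graph and a vertex $x$. For every $z$, it returns an $(x,z)$-path of weight at least $\min\{\alpha,\|P\|/4\}$ for every $(x,z)$-path $P$. Its rank is $4\alpha$.
\item $\Cycle(\tau)$ is given a graph with all weights at most $\tau/K$. If some cycle has norm at least $\tau/8$, it returns a cycle of weight at least $\tau$. Its rank is $\tau/8$.
\end{itemize}
For parameters at most $1$ these tasks ask for at most one edge of positive weight, and they are solved directly. In Sections~\ref{sec:frames} and~\ref{sec:main} we assume that the recursive calls are correct; Theorem~\ref{thm:main} verifies that their ranks decrease. A \emph{batch} is a set of calls with the same parameter whose inputs have total size linear in the size of the current graph.

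\section{Frames}\label{sec:frames}

\subsection{Growing a frame}
Fix a threshold $a>0$. A \emph{ladder} of a frame $H$ consists of two disjoint paths and at least five disjoint links, its rungs, joining them in the same order. The first and last rungs join the ends of the paths, which are the two left and two right \emph{corners}. We require that only corners are incident with other edges of $H$, and that the rungs other than the first two and last two have total weight at least $a$. By zigzagging, any left corner is joined to any right corner by a path of weight at least $a$ inside the ladder that avoids the other corners.

\begin{lemma}\label{lem:gain}
For every $D$ there is $\gamma>0$ with the following property. If a frame $H$ of maximum degree at most $D$ has $N$ links of weight at least $a$, or is given with $N$ disjoint ladders, then a cycle of weight $\Omega(N^\gamma a)$ can be found in polynomial time.
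\end{lemma}
\begin{proof}
Suppress the vertices of degree two. For links, apply Lemma~\ref{lem:special}.

Consider a ladder, and let $I$ be the set of its vertices other than the corners. Call the ladder \emph{critical} if $H-I$ is not 2-connected. As $H$ is 3-connected, $H-I$ is connected, and each of its leaf blocks contains two corners that are not cut vertices. So in the critical case there are exactly two leaf blocks, one containing the left corners and one the right corners. No other vertices exist, since two cut vertices would separate them. Hence these two blocks share a vertex or are joined by a bridge.

We convert ladders into special edges, starting with no special edges.
\begin{itemize}
\item If some ladder is not critical, replace $I$ by a special edge $xy$, where $x$ is adjacent to the left corners and $y$ to the right corners.
\item Otherwise, suppose that one of the two blocks $B$ of some ladder contains all special edges. Choose the ladder and $B$ with $|V(B)|$ maximum. Replace everything outside $B$ by one vertex $x$ adjacent to the two corners and the cut vertex $z$ of $B$. Declare $xz$ special.
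\end{itemize}
The graph stays 3-connected. Indeed, a separator of size at most two avoiding the new vertices would separate the old graph. A separator containing a new vertex cannot exist, as the retained graph is 2-connected and each new vertex has two neighbors in it. Degrees stay at most $D$. Every cycle lifts to the old graph, and the new special edge lifts to a path of weight at least $a$.

The second operation destroys no other ladder. Such a ladder is 2-connected, so it would lie in the other block. Then the 2-connected graph on $V(B)\cup I$ would lie in one of its own two blocks, contradicting the choice of $B$.

If we reach $N^{1/3}$ special edges, we apply Lemma~\ref{lem:special}. Otherwise we stop with $\Omega(N)$ critical ladders. For each of them there are ends $s,s'$ of special edges such that $s$ is outside its first block and $s'$ is outside its second. Some pair $s,s'$ serves $\Omega(N^{1/3})$ ladders.

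Take three internally disjoint $(s,s')$-paths. For each of these ladders, at most one path uses the shared vertex or the bridge to change blocks. So two of the paths cross the ladder, each exactly once, and the third avoids $I$. For a third of the ladders the avoiding path is the same. Together with one of the other two paths it forms a cycle that crosses each of these ladders exactly once. Reroute the cycle by zigzags.
\end{proof}

Now let $H$ be a frame in a 3-connected graph $\Gamma$, with a list of disjoint ladders. An edge is \emph{heavy} if its weight is at least $a$, and \emph{light} otherwise. A link that is a single heavy edge has \emph{score} $100$, and any other link $e$ has score $\min\{20,\lfloor w(e)/a\rfloor\}$. The score of $H$ is the sum of the scores of its links plus the number of listed ladders. We use two operations.

\smallskip\noindent\emph{Adding an $H$-path $W$ with ends $s,t$.}
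If no link contains both $s$ and $t$, then $H\cup W$ is a frame~\cite{BG}. If a link $f$ contains both, we replace its part between $s$ and $t$ by $W$. When $f$ was a single heavy edge, we put it back after the next opening. That opening will split the modified link, so that $s$ and $t$ are no longer on a common link.

\smallskip\noindent\emph{Opening a link $e$ with ends $u,v$ at an inner vertex $z$.}
The two halves of $e$ are paths from $z$ to $u$ and to $v$. By 3-connectivity and the augmenting path theorem, there are three rails from $z$ to $u$, to $v$, and to a vertex of $H$ outside $e$, whose inner vertices avoid $V(H)\setminus V(e)$. Choose them with the fewest edges outside $e$. Replace $e$ by the rails and any chosen set of rungs. The result is a frame: reroute $e$ along the first two rails, add the third, and add the rungs one by one. The ends of a rung never lie on a common link, by Lemma~\ref{lem:rails} and because $e$ contains no cycle.

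\smallskip
Both operations preserve branch vertices. Each raises the degree of at most three vertices by one, and every other vertex ends with its old degree or with degree at most four. We remove from the list every ladder that meets a modified link or an end of an added path. Subdividing a link lowers the score by at most one.

\begin{lemma}\label{lem:round}
Each of the following can be done in polynomial time by at most five operations.
\begin{itemize}
\item[(a)] Turn a given edge that is not a link into a link. If the edge is heavy, the score increases.
\item[(b)] Increase the score, provided that all heavy edges are links and we are given a path $R$ with $w(R)\geq\Lambda a$ that avoids the branch vertices and meets at most one link.
\end{itemize}
\end{lemma}
\begin{proof}
In both parts the score will be lost on at most one old link, which has score at most $20$. Subdivisions and removed ladders will cost at most $10$ more.

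(a) If the edge is not in $H$, add an $H$-path through it. Then open at each of its ends that is not a branch vertex, keeping all rungs. A heavy edge gains $100$.

(b) Let $e$ be the link met by $R$, if any, and let $X$ consist of the vertices of $H$ other than the inner vertices of $e$. Lemma~\ref{lem:BL} gives an $X$-path $W$ of weight at least $\Lambda a/54$ that has an inner vertex. All its edges are light.

If $W$ has no inner vertex on $e$, add it. Otherwise reroute $e$ along $W$ between the first and the last inner vertex of $W$ on $e$. Either the rerouted link contains a third of the weight of $W$, or one of the two remaining parts of $W$ does, and we add that part. In all cases we obtain a link $e^*$ of weight at least $6000a$ with only light edges.

Open $e^*$ at a vertex that leaves weight at least $2999a$ on both sides. It suffices to choose the rungs so that the new links and ladders score $40$. With all rungs kept, each half of $e^*$ is a union of links. If in each half the links of weight at least $a$ have total weight at least $40a$, each half scores $20$ and we are done.

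Otherwise, links of weight less than $a$ have total weight at least $2959a$. At least $300a$ of this lies on one rail or in one class of Lemma~\ref{lem:rails}.
\begin{itemize}
\item For a class, keep only its rungs of weight less than $a$. Group them consecutively into ladders, each using rungs of total weight at most $6a$. This gives at least $40$ disjoint ladders.
\item For a rail, walk along it and cut it at the first end of a rung at which the current piece has weight at least $a$. Keep one rung at each cut and no others. Each piece uses less than $2a$ of the $300a$, so at least $40$ pieces are links of weight at least $a$.\qedhere
\end{itemize}
\end{proof}

\subsection{Cutting a path into few segments}
Given $\tau$, put $b=\tau/K$ and
$$t_1=(K(\Lambda+2))^2,\quad t_{i+1}=t_i^2,\quad a_i=\tau/t_i,\quad c_1=b,\quad c_i=b\,t_i^{-1/4}\ (i\geq2).$$
Note that $(\Lambda+2)a_{i-1}\leq c_i$ for $i\geq2$. Let $r$ be the first index with $a_r\leq1$.

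\begin{lemma}\label{lem:segments}
There are an absolute constant $d$ and an algorithm with the following property. It is given $\tau$, a 3-connected graph $G$, a subgraph $J$ of maximum degree at most four, and at most $200$ vertices called \emph{anchors}. It returns a cycle of weight at least $\tau$, or sets $X_1\supseteq\dots\supseteq X_r$ containing the anchors such that:
\begin{itemize}
\item[(i)] $X_i$ is the set of branch vertices of a frame in $G$. Each component of $G-X_i$ meets at most one link of this frame and has at most $t_i^d$ neighbors. Each component of $G-X_1$ is joined by edges of $J$ to at most two vertices of $X_1$.
\item[(ii)] The edges of positive weight of any path $P$ are covered by edge-disjoint subpaths, called \emph{segments}, each having a level in $\{1,\dots,r\}$. At most $t_i^d$ segments have level $i$. Each of them is a single edge or has all its inner vertices in one component of $G-X_i$. For $i\geq2$, each has norm at most $c_i$.
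\end{itemize}
For each $i$, the algorithm makes $t_i^{O(1)}$ batches of calls to $\Path$ with parameter at most $c_i$. Its remaining work is polynomial in the input size and $\tau$.
\end{lemma}
\begin{proof}
\emph{States.}
A state of level $i$ consists of a spanning subgraph $G_i$ of $G$, a frame $H_i\subseteq G_i$ with a list of ladders, and a set of branch vertices called \emph{hubs}. Let $\Gamma_i$ be the core of $G_i$ and $X_i$ its vertex set.

For each edge of $\Gamma_i$, call $\Path(a_i)$ on its region. The \emph{representative} of the edge is the returned path, or the part of $H_i$ in the region if that is heavier. We reroute $H_i$ along representatives, and give each edge of $\Gamma_i$ the weight of its representative. Scores are measured in $\Gamma_i$ with threshold $a_i$. If an edge $xy$ of $\Gamma_i$ is light, then every $(x,y)$-path in its region has norm at most the weight of $xy$.

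\emph{Rounds.}
Put $H_0=J$. A round applies Lemma~\ref{lem:round} in $\Gamma_i$ and lifts the new frame to $G_i$. Then every vertex of degree more than four in $H_i$ that is not yet a hub becomes one. We delete from $G_i$ all its edges except those of $H_i$ and $H_{i-1}$. Finally we recompute the core and the representatives, which does not lower the score. A state is \emph{settled} if all heavy edges are links. We settle a state by rounds of type (a).

To start level $1$, take a subdivision of $K_4$ in $G$. Use Lemma~\ref{lem:round}(a) to make an edge at each anchor a link, then create the hubs, and settle. To start level $i>1$, copy the current state of level $i-1$, empty the list of ladders, and settle.

Branch vertices and hubs are never lost, $H_{i-1}\subseteq G_i$, and $X_i\subseteq X_{i-1}$. A round creates at most $15$ hubs. A new hub has bounded degree in $H_i$ and degree at most four in $H_{i-1}$. Hence every hub has degree at most an absolute constant $D$ in $G_i$, and $H_i$ has maximum degree at most $D$. By Lemma~\ref{lem:gain} there is a constant $d_0$ such that a score of $t_i^{d_0}$ yields a cycle of weight at least $t_ia_i=\tau$. In that case we stop. So fewer than $t_i^{d_0}$ rounds occur after each start of level $i$, and the numbers of hubs and of heavy edges at level $i$ are $t_i^{O(1)}$.

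Every deleted edge has an end at a hub. Thus $G-X_i$ and $G_i-X_i$ have the same components, and each has at most two neighbors in $G_i$. With the representatives as links, this gives (i). Moreover, a component of $G-X_{i+1}$ meets at most one link of $H_i$. Indeed, the branch vertices of $H_i$ lie in $X_{i+1}$ and $H_i\subseteq G_{i+1}$, so two such links would share two vertices.

\emph{Tests.}
Start all levels in order. Test $i$, for $i<r$, looks for a path of weight at least $\Lambda a_i$ in $\Gamma_i-X_{i+1}$. It adds two vertices, joined to all others by edges of weight zero, and calls $\Path(\Lambda a_i)$ between them. A path found in this way lifts into one component of $G-X_{i+1}$, so it satisfies the hypothesis of Lemma~\ref{lem:round}(b). We then perform a round of type (b) at level $i$, settle, and restart all later levels. Test $i$ is repeated only when level $i+1$ has changed.

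Level $i$ goes through at most $\prod_{j\leq i}(t_j^{d_0}+1)=t_i^{O(1)}$ states. Each needs one batch for its representatives and, if $i\geq 2$, at most one run of test $i-1$. This gives the stated bounds. At the end all tests fail, so every path of $\Gamma_i-X_{i+1}$ has norm less than $\Lambda a_i$.

\emph{Segments.}
Let $\mathcal P_0=\{P\}$. Given $\mathcal P_{i-1}$, cut its paths at all vertices of $X_i$. A resulting part becomes a segment of level $i$ if it has an end outside $X_i$, contains an edge outside $G_i$, or projects to a heavy edge of $\Gamma_i$. There are at most two parts of the first kind per path, two of the second kind per hub, and one of the third kind per heavy edge. The maximal paths formed by the other parts make up $\mathcal P_i$. By induction, the number of segments of level $i$ and the size of $\mathcal P_i$ are at most $t_i^d$ for a suitable $d$.

The paths of $\mathcal P_i$ project to paths of light edges in $\Gamma_i$, and projection does not decrease the norm. For $i=r$, light edges have weight zero, so the segments cover all edges of positive weight. A segment of level $i+1$ projects to a path of $\Gamma_i$ that, apart from its two end edges, lies in $\Gamma_i-X_{i+1}$. Its norm is therefore at most $(\Lambda+2)a_i\leq c_{i+1}$.
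\end{proof}

\section{Long paths and cycles}\label{sec:main}

\subsection{Paths from a fixed vertex}
We begin with a simple subroutine. Given a block and $\alpha$, fix an edge $e=xy$, call $\Path(2\alpha)$ for $x,y$ in the block without $e$, and add $e$. By halving, the resulting cycle has weight at least $\min\{2\alpha,\|C\|/2\}$ for every cycle $C$ of the block. Halving again joins any two vertices of the block by a path of weight at least
\begin{equation}\label{eq:block}
\min\{\alpha,\|C\|/4\}.
\end{equation}
The next lemma treats paths whose mass is not concentrated on any cycle. It finds a path whose weight is much larger than their norm.

\begin{lemma}\label{lem:spread}
There are an absolute constant $\xi>0$ and an algorithm that, given $G$, $x$ and $\alpha$, finds an $(x,z)$-path of weight at least $\alpha$ for every $z$ satisfying the following condition. There is an $(x,z)$-path $P$ with $\|P\|\geq\alpha/100$ such that no edge of $P$, and no cycle in a block containing an edge of $P$, has mass more than $\xi\mu(P)$. The algorithm makes $O(1)$ batches of calls to $\Path(v)$, $\Path(2v)$ and $\Targets(v)$ for each $v=\alpha/2^j\leq\alpha/10^4$, down to the first $v\leq1$.
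\end{lemma}
\begin{proof}
Root the decomposition of each block $B$ at an edge incident with its vertex $x_B$ closest to $x$. Consider an $(x_B,z_B)$-path in $B$, and the path of the decomposition from the root to the closest node containing $z_B$. The former crosses each 2-separation along the latter at most once, from the parent side to the child side. It therefore splits into \emph{pieces}, one for each node. Each piece projects to a path of the skeleton that avoids the edges leading to the previous and the next node. A bridge is a piece by itself.

\emph{The algorithm.}
For each $v$, compute the paths in (\ref{eq:block}) with parameter $v$. Give each skeleton edge the weight found by $\Path(v)$ in its region. In each rigid skeleton, delete the parent edge and reset weights of at least $v/2$ to zero. Call $\Targets(v)$ from each end of the parent edge, both with and without deleting the other end. Store the returned paths, and also these paths without their last edge.

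Credit a piece with its weight if it is stored, and in any case with at least the weight of its heaviest skeleton edge. Pieces interact only through the two vertices of each separation. So dynamic programming along the decomposition, with $O(1)$ states per separation, finds an $(x_B,z_B)$-path of maximum credit. Concatenate the best paths found in the blocks between $x$ and $z$.

\emph{Analysis.}
Each piece of $P$ has mass at most $9\xi\mu(P)$. For rigid nodes this follows from Lemma~\ref{lem:BL}, applied to the masses of the parts of $P$ in the regions. For triangles and bonds, the piece extends to a cycle.

Let $q_0$ be a large constant and $\xi=1/(20q_0)$. The $q_0$ most massive pieces carry less than half of $\mu(P)$. Hence, for some $q>q_0$, there are $q$ pieces of mass at least $\mu(P)/q^2$. Call them \emph{good}. Choose $v$ with $\alpha q^{-1/3}/2<v\leq\alpha q^{-1/3}$. Each good piece has norm at least $8v$. (All values $v\leq1$ have the same effect, since weights are integers.)

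We show that a block with $k\geq1$ good pieces yields weight $\Omega(\sqrt k\,v)$. The total is then $\Omega(\sqrt q\,v)\geq\alpha$. For bounded $k$, use (\ref{eq:block}) with a cycle containing $1/9$ of the mass of a good piece; a bridge is used as it is. So let $k$ be large, and ignore the first and last good piece.

If half of the good pieces use a skeleton edge of weight at least $v/2$, then $P$ itself has credit $\Omega(kv)$. Otherwise, $\Omega(k)$ good pieces use no such edge. Their projections have norm at least $8v$, so their nodes are rigid. For each of them, a stored path of weight at least $v$ has the same ends. If the piece avoids one end of the parent edge, the stored path can be taken to avoid it too. Let $h=\lceil\sqrt k\rceil$.

Suppose that a vertex $y$ lies in $h$ of these nodes. For all but at most four of them, $y$ belongs to both adjacent separations and the piece avoids $y$. Replace these pieces by stored paths avoiding $y$. Such a path meets the other nodes only in its ends, so we obtain a path of credit $\Omega(hv)$.

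Otherwise, taking every $h$-th of these nodes gives $\Omega(\sqrt k)$ vertex-disjoint skeletons. Select every second one, omitting the first and the last. The stored path of a selected node can use the edge leading to the next node only as its last edge; if it does, drop that edge. We get a path of weight at least $v/2$ from the previous separation to the next one.

Consecutive selected paths can be joined through the unselected skeleton between them. Indeed, by 2-connectivity each of its two separations is linked to the neighboring selected separation by two disjoint paths. We use the path ending at the required vertex, which avoids the other vertex of that separation. A rigid skeleton stays connected when two edges are deleted, so these two paths can be joined inside it. We reach $x_B$ and $z_B$ in the same way. The credit is $\Omega(\sqrt k\,v)$.
\end{proof}

\begin{lemma}\label{lem:targets}
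$\Targets(\alpha)$ can be implemented with one batch of calls to $\Path(2\alpha)$, and with Lemma~\ref{lem:spread} for the parameters $\alpha,\alpha/2,\alpha/4,\dots$
\end{lemma}
\begin{proof}
Let $P$ be an $(x,z)$-path of positive weight. If it satisfies the condition on masses in Lemma~\ref{lem:spread}, apply that lemma with a parameter between $\min\{\alpha,\|P\|\}$ and twice this value. Otherwise, a bridge or a cycle in one of the blocks between $x$ and $z$ has mass more than $\xi\mu(P)$. A bridge lies on every $(x,z)$-path, and its weight is at least $\|P\|/4$. For a cycle, the subroutine behind (\ref{eq:block}) loses only a factor of two in mass before it calls $\Path$. It thus finds a cycle of weight at least $\min\{2\alpha,(\xi/2)^{1/p}\|P\|\}\geq\min\{2\alpha,\|P\|/2\}$, and we halve it.
\end{proof}

\subsection{Cycles through two edges}
A cycle may pass through a component of $G-X_i$ many times. We show that one pass suffices, at a small loss in mass.

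\begin{lemma}\label{lem:single}
Let $G$ be 3-connected, let $X$ be one of the sets $X_i$ of Lemma~\ref{lem:segments}, and let $F$ be a component of $G-X$ with $k$ neighbors. Let $P$ be a cycle through two edges $e_0,e_1$ with ends in $X$, and let $\pi\subseteq P$ be a pass through $F$. Then some cycle through $e_0,e_1$ meets $F$ only in a subpath $\pi'$ with the following properties: its ends lie in $N(F)$, each of its edges has an end in $F$, at most one of its inner vertices is outside $F$, and $\mu(\pi')\geq\mu(\pi)/2k$.
\end{lemma}
\begin{proof}
Take a spanning tree of $F$ containing all edges of $P$ inside $F$. For each $z\in N(F)$, attach as separate leaves the edges of $P$ from $z$ to $F$, or one arbitrary such edge if $P$ has none. The tree paths from these at most $2k$ leaves to $\pi$ cut $\pi$ into at most $2k$ parts. Let $\rho$ be a part of maximum mass. An edge of $\rho$ splits the leaves into two classes, and every tree path between the classes contains $\rho$. Let $A,B\subseteq N(F)$ be the vertices represented in the two classes, with $|A|\leq|B|$.

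We define a graph $G^*$ with an edge $\varepsilon$. If $|A|\geq2$, replace $F$ by an edge $\varepsilon=u_Au_B$, with $u_A$ adjacent to $A$ and $u_B$ adjacent to $B$. If $A=\{z\}$, replace $F$ by one vertex $u$ adjacent to $N(F)$, and let $\varepsilon=zu$. The graph $G^*$ is 3-connected. Indeed, it still has a frame with branch vertex set $X$, and, since $k\geq3$, every other vertex has three paths to $X$ that share only their start.

The cycle $P$ becomes a closed walk of $G^*$ that uses each of $e_0,e_1$ once. It uses $\varepsilon$ once, or twice if $A=\{z\}$ and both edges of $P$ at $z$ lead to $F$. The edges $e_0,e_1,\varepsilon$ have no common end, as $P$ would have degree three there. If they do not form a cut, they lie on a cycle of $G^*$. We lift it using the tree path through $\rho$.

Suppose that they form a cut. By parity, $\varepsilon=zu$ is used twice. The two passes of $P$ through $F$ that end at $z$ form a path $\pi'\supseteq\pi$ with ends $t\ne t'$. Let $S$ be the side of the cut containing $z$; then $t,t'\notin S$. Add a new edge $tt'$ to the 2-connected graph $G^*-u$, and take a cycle through $e_0$ and $tt'$. It must also use $e_1$. Replace its part in $S$ by the part of $P$ in $S$ between $e_0$ and $e_1$, which avoids $z$. Then replace $tt'$ by $\pi'$.
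\end{proof}

\begin{lemma}\label{lem:ear}
There are an absolute constant $C$ and an algorithm with the following property. It is given $b>0$ and a 3-connected graph $G$ with an edge $e_0$ of weight zero. It returns a cycle of weight at least $Kb$, or, for every edge $e_1$ with $w(e_1)\geq b$, a cycle through $e_0,e_1$ whose other edges have a total weight $v$ such that
$$v\geq b/4\qquad\text{or}\qquad \mu(P-e_0-e_1)\leq C\,v\,b^{p-1}\ \text{ for all cycles $P$ through $e_0,e_1$.}$$
It calls $\Targets(b)$ twice and Lemma~\ref{lem:segments} with $\tau=Kb$ at most twice. It also makes $t_i^{O(1)}$ batches of calls to $\Path(c_i)$ for each $i$.
\end{lemma}
\begin{proof}
Call an edge \emph{large} if its weight is at least $b$. Let $e_0=xy$. Call $\Targets(b)$ from $y$ in $G-x$, and from $x$ in $G-y$. For every $e_1$ adjacent to $e_0$ this gives $v\geq\min\{b,\|P-e_0-e_1\|/4\}$. If $v<b/4$, then $\mu(P-e_0-e_1)\leq(4v)^p\leq4vb^{p-1}$.

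Let $e_1$ be disjoint from $e_0$. If a cycle contains $e_0,e_1$ and another large edge, we are done. Otherwise every other large edge forms a cut with $e_0,e_1$, so $G$ has at most two large edges. Apply Lemma~\ref{lem:segments} with $\tau=Kb$, with the ends of $e_0,e_1$ as anchors and with empty $J$.

For each $i$ and each component $F$ of $G-X_i$, choose in all possible ways two ends and at most one further vertex in $N(F)$. Call $\Path(c_i)$ on the graph consisting of $F$ and its edges to the chosen vertices. For every returned path, and every single edge other than $e_0,e_1$, look for a cycle containing it together with $e_0,e_1$. Return the best cycle.

Suppose $v<b/4$, and consider a segment of level $i$ of $P-e_0$ other than $e_1$. Let $m$ be its mass. If the segment is a single edge, its weight is at most $v$. Otherwise it lies in a pass of $P$, and Lemma~\ref{lem:single} gives $v\geq\min\{c_i,(m/2t_i^d)^{1/p}\}$. Also $m\leq c_i^p$ for $i\geq2$, and $v<c_1$. In all cases $m\leq2t_i^d\min\{v,c_i\}^p\leq2t_i^d\,v\,c_i^{p-1}$. Therefore
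$$\mu(P-e_0-e_1)\leq2vb^{p-1}\Big(t_1^{2d}+\sum_{i\geq2}t_i^{2d-(p-1)/4}\Big).$$
For $p\geq8d+5$ the last sum is less than $1$.
\end{proof}

\subsection{Graphs with light edges}
In this subsection $b=\tau/K$ and $\eta=1/(10K^2)$. Since $b=\tau/1000$, any fixed multiple of $b^p$ is negligible compared with $(\tau/8)^p$ when $p$ is large.

\begin{lemma}\label{lem:rigid}
Let $G$ be 3-connected, with all weights at most $b$ and with a cycle $P$ of mass at least $\eta(\tau/8)^p$. A cycle of weight at least $\tau$ can be found with $O(1)$ batches of calls to $\Cycle(\theta\tau)$, two applications of Lemma~\ref{lem:segments}, and two batches of applications of Lemma~\ref{lem:spread} with $\alpha=9\tau$.
\end{lemma}
\begin{proof}
If some cycle has $2K$ edges of weight more than $\theta b$, we find one and stop. Otherwise reset all such weights to zero. The cycle $P$ keeps half of its mass, and $\Cycle(\theta\tau)$ may now be called on any subgraph.

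\medskip\noindent{\bf Claim A.} {\it For any admissible $J$ and anchors, we can find a cycle of weight at least $\tau$, or a cycle of weight at least $\theta\tau$ inside a component of $G-X_1$, where $X_1$ is given by Lemma~\ref{lem:segments}.}

\begin{proof}[Proof of Claim A]
Consider the segments of $P$ minus an edge. Those of levels at least two have total mass at most $\sum_{i\geq2}t_i^dc_i^p\leq b^p$. There are at most $t_1^d$ segments of level one, and their end edges have negligible mass. Hence some component $F$ of $G-X_1$ contains a path of mass at least $2\eta'(\tau/8)^p$, for an absolute constant $\eta'>0$.

In every component fix a vertex $x$, and run $\Cycle(\theta\tau)$ and Lemma~\ref{lem:spread} with $\alpha=9\tau$. Joining $x$ to the above path in $F$, and taking the better side, gives a path $P'$ from $x$ of mass at least $\eta'(\tau/8)^p$.

If $F$ has a cycle of mass at least $(\theta\tau/8)^p$, then $\Cycle(\theta\tau)$ succeeds. Otherwise $P'$ satisfies the condition of Lemma~\ref{lem:spread}, because $\theta^p\leq\xi\eta'$ and $\|P'\|\geq9\tau/100$ for large $p$. We obtain a path of weight at least $9\tau$. Lemma~\ref{lem:BL} turns it into a cycle of $G$ of weight at least $\tau$.
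\end{proof}

Two disjoint cycles of weight at least $\theta\tau$ suffice. Indeed, join them by three disjoint paths. For each two of these paths, take on both cycles the arc through the end of the third. This gives three cycles that cover each edge of the two cycles twice, so one has weight at least $4\theta\tau/3>\tau$.

Call $\Cycle(\theta\tau)$ on $G$ to get a cycle $C_1$ of weight at least $\theta\tau$. We may assume that its weight is less than $\tau$. Cut it by between $3$ and $200$ anchors into arcs of weight at most $\tau/100$, and apply Claim A with $J=C_1$. We get a cycle $C_2$ in a component $F$. By Lemma~\ref{lem:segments}(i), $C_1$ passes through $F$ at most once, and it does so within one arc.

If $C_1$ and $C_2$ are disjoint, we are done. If they share at least two vertices, replace the part of that arc between the first and last common vertex by the heavier arc of $C_2$. The new cycle has weight at least $(\theta-0.01+\theta/2)\tau>\tau$.

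It remains that they share exactly one vertex. Apply Claim A again with $J=C_1\cup C_2$, taking as anchors this vertex and two more vertices on each cycle. We get a cycle $C_3$ in a component $F'$. If both $C_1$ and $C_2$ met $F'$, they would enter and leave it through the same two vertices, which is impossible. So $C_3$ is disjoint from one of them.
\end{proof}

\begin{lemma}\label{lem:cycle}
$\Cycle(\tau)$ can be implemented with one batch of calls to $\Path(b)$ and one application of each of Lemmas~\ref{lem:ear} and~\ref{lem:rigid} per rigid node.
\end{lemma}
\begin{proof}
Treat each block separately, with an arbitrary root edge. Give each skeleton edge the weight found in its region by $\Path(b)$, truncated at $b$. Give parent edges weight zero. Call an edge \emph{large} if its weight is $b$. We try three things.
\begin{enumerate}
\item Look for a cycle containing the found paths of $K$ large edges with edge-disjoint regions.
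\item Apply Lemma~\ref{lem:rigid} to every rigid skeleton.
\item For every node and every large edge of it, find a cycle of the skeleton through this edge and the parent edge. Let $v$ be the weight of its other edges. For rigid nodes use Lemma~\ref{lem:ear}; for the others the cycle is unique. Along any downward path of the decomposition that follows large edges, these cycles combine into a cycle of weight at least the sum of the values $v$.
\end{enumerate}
Suppose that no cycle of weight $\tau$ is found, and let $P$ be any cycle. Start at the topmost node in which $P$ projects to a cycle, and follow the large edges used by $P$. This gives a tree, in which large real edges count as leaves. By step 1 it has fewer than $K$ leaves. So it is a union of at most $K$ downward paths, and it has at most $2K$ nodes that are its root, a leaf, or a branching node. The large real edges and the root edge contribute at most $Kb^p$ to $\mu(P)$.

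The \emph{own mass} of a node is the mass of $P$ in the regions of its edges that are not large. It is at most the mass of these edges in the skeleton. By step 2, and trivially for triangles and bonds, every own mass is less than $\eta(\tau/8)^p$.

In each of the remaining nodes, $P$ uses the parent edge and exactly one large edge. Let $v$ be the corresponding value. By step 3, the values $v$ sum to less than $\tau$ on each of the downward paths. Hence at most $4K^2$ of these nodes have $v\geq b/4$. Any other such node has own mass at most $Cvb^{p-1}$, by Lemma~\ref{lem:ear} or, for triangles and bonds, directly. Altogether,
$$\mu(P)\leq Kb^p+(2K+4K^2)\,\eta\,(\tau/8)^p+KC\tau b^{p-1}<(\tau/8)^p .\qedhere$$
\end{proof}

\subsection{Paths between two vertices}

\begin{lemma}\label{lem:path}
$\Path(\tau)$ can be implemented with one batch of calls to $\Cycle(\tau')$ for each $\tau'=4\tau/2^j\geq1$, and one application of Lemma~\ref{lem:ear} per rigid node for each $b=\tau/2^j$ with $1/16\leq b\leq\tau/8$.
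\end{lemma}
\begin{proof}
Add the edge $xy$ if necessary, restrict to its block, and process the decomposition bottom-up. Give each skeleton edge the weight of the path found in its region, and give the parent edge $e_0$ weight zero. By induction it suffices to find, in each skeleton, a cycle through $e_0$ of weight at least $M=\min\{\tau,\|P\|\}$ for every cycle $P$ through $e_0$. This is trivial for bonds and triangles. So consider a rigid node with $M\geq1$, and let $e_1$ be a heaviest edge of $P$, of weight $w_1$.

\medskip\noindent{\bf Case 1. $w_1<63M/64$.}
Take $\tau'\in[2M,4M]$. If $P$ has $K/2$ edges of weight more than $\tau'/K$, we find a cycle through $e_0$ and $K/2$ such edges. Otherwise reset all these weights to zero. The mass of $P$ remains at least
$$M^p-\tfrac K2(63M/64)^p\geq(M/2)^p\geq(\tau'/8)^p.$$
So $\Cycle(\tau')$ returns a cycle of weight at least $2M$. Halving gives a cycle through $e_0$ of weight at least $M$.

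\medskip\noindent{\bf Case 2. $w_1\geq63M/64$.}
Apply Lemma~\ref{lem:ear} with $b\in[M/16,M/8]$. If it returns a cycle of weight $Kb\geq2M$, halve it. Otherwise we get a cycle through $e_0,e_1$ of weight $w_1+v$. If $v\geq b/4$, this is at least $M$. If not, then for $p\geq C$,
$$(w_1+v)^p\geq w_1^p+p\,v\,w_1^{p-1}\geq w_1^p+C\,v\,b^{p-1}\geq\mu(P)\geq M^p.\qedhere$$
\end{proof}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
There are an absolute constant $p$ and a deterministic algorithm with the following property. Given an undirected graph with non-negative integer edge weights, vertices $x,y$ and a number $\tau$, it finds an $(x,y)$-path of weight at least
$$\min\Big\{\tau,\ \Big(\sum_{e\in E(P)}w(e)^p\Big)^{1/p}\Big\}$$
for every $(x,y)$-path $P$. Its running time is polynomial in the size of the graph and in $\tau$.
\end{theorem}
\begin{proof}
We run $\Path(\tau)$, with weights truncated at $\lceil\tau\rceil$. The proofs above impose finitely many lower bounds on $p$, each in terms of constants that do not depend on $p$. Choose $p$ to satisfy them all.

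Next we check that ranks decrease. Lemma~\ref{lem:segments} makes calls of rank at most $b$, and Lemma~\ref{lem:ear} makes calls of rank at most $4b$. Lemma~\ref{lem:spread} makes calls of rank at most $4\alpha/10^4$. Consequently:
\begin{itemize}
\item $\Path(\tau)$, of rank $\tau$, makes calls of rank at most $\tau/2$;
\item $\Targets(\alpha)$, of rank $4\alpha$, makes calls of rank at most $2\alpha$;
\item $\Cycle(\tau)$, of rank $\tau/8$, calls $\Cycle(\theta\tau)$ and otherwise makes calls of rank at most $4\tau/K$.
\end{itemize}
Thus a call of rank $\rho$ makes only calls of rank at most $\theta\rho$. Correctness follows by induction from Lemmas~\ref{lem:targets}, \ref{lem:cycle} and~\ref{lem:path}.

For the running time, note that the skeletons of a graph have linear total size, so that the same step performed in all of them is one batch. By the bounds stated in the lemmas, for every $t\geq1$ a call of rank $\rho$ makes $O(t^{O(1)})$ batches of rank at least $\rho/t$. Its other work is polynomial in the input size $m$ and in $\rho$.

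We show by induction that the time is $O(m^{d_1}\rho^{d_2})$. Take $d_1$ and $d_2$ large enough to cover the non-recursive work. A batch of rank at most $\rho/t$ then costs a fraction $O(t^{-d_2})$ of the bound, with a constant that depends on $d_1$ but not on $d_2$. Since $t\geq1/\theta$ for every batch, these fractions sum to less than $1/2$ once $d_2$ is large enough.
\end{proof}

\section{Long circuits}\label{sec:circuits}
Let $c=1/p$.

\begin{theorem}\label{thm:marked}
For \textsc{Marked Cycle} and \textsc{Longest Circuit}, a solution of value at least $L^c$ can be found in deterministic polynomial time, where $L$ is the optimum. The same holds for \textsc{Longest Cycle} and \textsc{Longest Path}.
\end{theorem}
\begin{proof}
Give marked edges weight one and all other edges weight zero. For each edge $e=xy$, apply Theorem~\ref{thm:main} to $G-e$ with $\tau=|E(G)|$, and add $e$. If $e$ lies on an optimal cycle, the result has weight at least $w(e)+(L-w(e))^c\geq L^c$. Marking all edges gives \textsc{Longest Cycle}. Trying all pairs of ends gives \textsc{Longest Path}.

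For \textsc{Longest Circuit}, replace each vertex by a clique with one vertex for each incident edge, and mark exactly the original edges. A circuit of $G$ with $k$ edges becomes a cycle with $k$ marked edges. Conversely, contracting the cliques turns a cycle with $k\geq1$ marked edges into a circuit with $k$ edges.
\end{proof}

\begin{corollary}\label{cor}
Each of the following can be found in polynomial time.
\begin{itemize}
\item[(i)] A cycle through at least $L^c/2$ vertices of a given set, if some cycle passes through $L$ of them.
\item[(ii)] A cycle of weight at least $(1-c)W/\ell^{1-c}$, if the edges have non-negative weights written in binary and some cycle with $\ell$ edges has weight $W$.
\item[(iii)] A cycle of length $2\delta+\Omega(k^c)$ in a 2-connected $n$-vertex graph of minimum degree $\delta\leq n/2$ whose longest cycle has length $2\delta+k$.
\end{itemize}
\end{corollary}
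\begin{proof}
For (i), mark the edges incident with the given set.

For (ii), try every weight as a threshold and mark the edges that reach it. Let $W'$ be the best weight obtained. If $w_1\geq\dots\geq w_\ell$ are the weights on the given cycle, then $W'\geq j^cw_j$ for each $j$. Hence $W\leq W'\sum_{j\leq\ell}j^{-c}\leq W'\ell^{1-c}/(1-c)$.

For (iii), we use~\cite[Theorem 1]{FGSS}. It states that, for a non-decreasing subadditive function $f$, a polynomial-time algorithm finding cycles of length $f(L)$ yields one finding cycles of length $2\delta+\Omega(f(k))$ in such graphs. Take $f(L)=L^c$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AYZ} {\sc N.~Alon, R.~Yuster, and U.~Zwick}, {\em Color-coding}, J. ACM, 42 (1995), pp.~844--856.
\bibitem{BG} {\sc D.~W. Barnette and B.~Gr\"unbaum}, {\em On Steinitz's theorem concerning convex 3-polytopes and on some properties of planar graphs}, in The Many Facets of Graph Theory, Springer, 1969, pp.~27--40.
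\bibitem{BH} {\sc A.~Bj\"orklund and T.~Husfeldt}, {\em Finding a path of superlogarithmic length}, SIAM J. Comput., 32 (2003), pp.~1395--1402.
\bibitem{BHK} {\sc A.~Bj\"orklund, T.~Husfeldt, and S.~Khanna}, {\em Approximating longest directed paths and cycles}, in ICALP 2004, pp.~222--233.
\bibitem{BL} {\sc J.~A. Bondy and S.~C. Locke}, {\em Relative lengths of paths and cycles in 3-connected graphs}, Discrete Math., 33 (1981), pp.~111--122.
\bibitem{CGYZ} {\sc G.~Chen, Z.~Gao, X.~Yu, and W.~Zang}, {\em Approximating longest cycles in graphs with bounded degrees}, SIAM J. Comput., 36 (2006), pp.~635--656.
\bibitem{Dirac} {\sc G.~A. Dirac}, {\em In abstrakten Graphen vorhandene vollst\"andige 4-Graphen und ihre Unterteilungen}, Math. Nachr., 22 (1960), pp.~61--85.
\bibitem{FM} {\sc T.~Feder and R.~Motwani}, {\em Finding large cycles in Hamiltonian graphs}, Discrete Appl. Math., 158 (2010), pp.~882--893; ECCC TR06-156.
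\bibitem{FMS} {\sc T.~Feder, R.~Motwani, and C.~Subi}, {\em Approximating the longest cycle problem in sparse graphs}, SIAM J. Comput., 31 (2002), pp.~1596--1607.
\bibitem{FG} {\sc F.~V. Fomin and P.~A. Golovach}, {\em Long circuits and large Euler subgraphs}, arXiv:1304.5746, 2013.
\bibitem{FGSS} {\sc F.~V. Fomin, P.~A. Golovach, D.~Sagunov, and K.~Simonov}, {\em Approximating long cycle above Dirac's guarantee}, arXiv:2305.02011, 2023.
\bibitem{FR} {\sc M.~F\"urer and B.~Raghavachari}, {\em Approximating the minimum-degree Steiner tree to within one of optimal}, J. Algorithms, 17 (1994), pp.~409--423.
\bibitem{Gabow} {\sc H.~N. Gabow}, {\em Finding paths and cycles of superpolylogarithmic length}, SIAM J. Comput., 36 (2007), pp.~1648--1671.
\bibitem{GN} {\sc H.~N. Gabow and S.~Nie}, {\em Finding long paths, cycles and circuits}, in ISAAC 2008, pp.~752--763.
\bibitem{HT} {\sc J.~E. Hopcroft and R.~E. Tarjan}, {\em Dividing a graph into triconnected components}, SIAM J. Comput., 2 (1973), pp.~135--158.
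\bibitem{JW} {\sc B.~Jackson and N.~C. Wormald}, {\em Longest cycles in 3-connected graphs of bounded maximum degree}, in Graphs, Matrices, and Designs, Dekker, 1993, pp.~237--254.
\bibitem{KMR} {\sc D.~Karger, R.~Motwani, and G.~D.~S. Ramkumar}, {\em On approximating the longest path in a graph}, Algorithmica, 18 (1997), pp.~82--98.
\bibitem{Lovasz} {\sc L.~Lov\'asz}, {\em Combinatorial Problems and Exercises}, North-Holland, 1979.
\bibitem{RS} {\sc N.~Robertson and P.~D. Seymour}, {\em Graph minors XIII. The disjoint paths problem}, J. Combin. Theory Ser. B, 63 (1995), pp.~65--110.
\bibitem{Tutte} {\sc W.~T. Tutte}, {\em Connectivity in Graphs}, University of Toronto Press, 1966.
\end{thebibliography}
\end{document}
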